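# Configuration spaces classify links up to link homotopy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Koschorke's conjecture that a link in $\mathbb R^3$ is determined, up to link homotopy, by the homotopy class of its Gauss map to the configuration space. The same holds for links and spatial graphs in every non-compact $3$-manifold. We deduce this from a convergence theorem for the multilinear stage of manifold calculus for link maps, valid in all $3$-manifolds. In dimension $4$ the method gives a necessary and sufficient homotopy-theoretic condition for a collection of surfaces to be homotopic to disjoint surfaces. Along the way we identify Milnor's link group with the fundamental group of a space of sections.

**Contents.** 1. Introduction. 2. A link map and its formal complement. 3. Preliminaries and outline of the proof. 4. Proposition A: cutting the components open. 5. Proposition B: arcs. 6. Proof of the main theorems. 7. Applications and examples.

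## 1. Introduction

Let $N$ be a connected smooth manifold without boundary, and let $P=(P_1,\dots,P_n)$ be a tuple of finite simplicial complexes, for instance $n$ circles. A **link map** is a tuple of maps $f_i\colon P_i\to N$ with pairwise disjoint images. Link maps form a space $\mathrm{Link}(P;N)$, and a path in this space is a **link homotopy**. Thus a component may pass through itself, but not through the others. For circles in a $3$-manifold this relation was introduced by Milnor [Mil54].

Write $\mathrm{Conf}_I(N)$ for the space of injections of a finite set $I$ into $N$, and put $[n]=\{1,\dots,n\}$. Every link map has a **Gauss map**
$$f_1\times\dots\times f_n\colon P_1\times\dots\times P_n\longrightarrow \mathrm{Conf}_{[n]}(N).$$
We show that in dimension $3$ this map is a complete invariant.

**Theorem 1.1.** *Let $N$ be a non-compact $3$-manifold and let $P_1,\dots,P_n$ be connected graphs. Then the Gauss map defines an injection*
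$$\kappa\colon \pi_0\mathrm{Link}(P;N)\longrightarrow[P_1\times\dots\times P_n,\ \mathrm{Conf}_{[n]}(N)].$$

**Remark 1.2.** For circles in $\mathbb R^3$ this is Koschorke's conjecture; see [Kos97] and [CKKS17]. It was known for homotopy Brunnian links [Kos97, CKS15] and for three components [DGK+13]. Cohen, Komendarczyk, Koytcheff and Shonkwiler proved the analogue for string links [CKKS17]. To our knowledge the conjecture was open for general links with four or more components. Habegger and Lin [HL90] classified links in $\mathbb R^3$ up to link homotopy in a different way, as orbits of a group acting on string links. We do not use these results, and we make no assumption on $\pi_1N$ or $\pi_2N$.

Here are some special cases, which we discuss in Section 7.

**Example 1.3.**

(a) For two circles in $\mathbb R^3$ the configuration space is homotopy equivalent to $S^2$, and $\kappa$ is the linking number.

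(b) Links in a closed $3$-manifold are classified by their Gauss maps in the punctured manifold. The puncture cannot be omitted.

(c) There is an algorithm that decides whether two spatial graphs in $\mathbb R^3$ are link homotopic.

### Formal link maps

The Gauss maps of the sublinks of a link are compatible with one another. Our main theorem concerns the structure obtained by asking for this compatibility only up to coherent homotopy. For $I\subset[n]$ put
$$P_I=\prod_{i\in I}P_i,\qquad Q_I=P_I\times\prod_{j\notin I}CP_j\ \subset\ \prod_{j\in[n]}CP_j,$$
where $CP_j\supset P_j$ is the cone on $P_j$, and $C\emptyset$ is a point.

**Definition 1.4.** A **formal link map** is a tuple of maps $\varphi_i\colon Q_{\{i\}}\to N$ such that $\varphi_i(x)\ne\varphi_j(x)$ whenever $i\neq j$ and $x\in Q_{\{i,j\}}$. We write $T(P;N)$ for the space of formal link maps.

Link maps are the formal link maps for which each $\varphi_i(x)$ depends only on the coordinate $x_i$.

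**Theorem 1.5 (Main theorem).** *Consider the inclusion $\mathrm{Link}(P;N)\to T(P;N)$.*

1. *If $\dim N=3$ and all $\dim P_i\le1$, it is bijective on $\pi_0$ and surjective on $\pi_1$ at every base point.*
2. *If $\dim N=4$ and all $\dim P_i\le2$, it is surjective on $\pi_0$.*

Here $N$ may be closed or non-orientable, and the $P_i$ may be disconnected. The second part gives a criterion for disjoining surfaces in a dimension where the Whitney trick fails.

**Corollary 1.6.** *Let $A_i\colon P_i\to N$, for $1\le i\le n$, be maps from finite $2$-complexes to a $4$-manifold. They are homotopic to maps with pairwise disjoint images if and only if the product maps $P_I\to N^I$ lift to $\mathrm{Conf}_I(N)$, homotopy coherently in $I\subset[n]$.*

### Density of discs

The density viewpoint comes from the work of Barkan, Steinebrunner and Zhang [BSZ25]. They show that discs are dense in the open-closed surface category: morphisms can be recovered from the presheaves that their source and target define on unions of discs. Their proof writes a circle as a colimit of intervals, and measures the error in this description by arcs running to the free boundary.

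Theorem 1.5 is a density statement of this kind. The test objects are unions of discs coloured by $[n]$, with at most one disc of each colour. Up to homotopy they form the poset of subsets of $[n]$. The presheaves defined by $P$ and $N$ are $I\mapsto P_I$ and $I\mapsto\mathrm{Conf}_I(N)$, and $T(P;N)$ is the space of maps between them.

Our proof loosely resembles that of [BSZ25], though it uses none of its theorems. We drill out a skeleton of the link, which creates a free boundary and cuts the closed components into discs. We then show that the remaining error is generated by arcs. In our setting the error does not vanish. However, each arc joins a component to itself, so its contribution can be absorbed by a link homotopy.

We compare one component at a time. The last component of a link map lies in the complement $W$ of the others. The last component of a formal link map lies in a larger space $F$, the *formal complement* of Definition 2.2. On fundamental groups the comparison reads as follows.

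**Theorem 1.7.** *Let $K_1,\dots,K_k$ be disjoint finite subcomplexes of codimension at least $2$ in a triangulated manifold $N$ of dimension $3$ or $4$. Then $\pi_1F$ is Milnor's link group: it is the quotient of $\pi_1W$ by the relations that any two meridians of the same $K_j$ commute.*

### Related work

a. *Manifold calculus.* When the $P_i$ are manifolds, $T(P;N)$ is a model for the stage $T_{(1,\dots,1)}$ of the multivariable calculus of Munson and Volić [MV12]. Link maps were studied by calculus in [Mun08, GM10], with estimates that do not cover the dimensions considered here. For knotted arcs in $3$-manifolds, Kosanović [Kos24] proved that the maps to the stages of the embedding tower are surjective on components.

b. *Whitney towers.* Schneiderman and Teichner [ST14] characterise the collections of $2$-spheres in a $4$-manifold that can be pulled apart by the existence of a non-repeating Whitney tower of high enough order. The condition in Corollary 1.6 involves only the homotopy types of the configuration spaces and their projections.

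c. *Tools.* Applying the higher Blakers–Massey theorem to cubes of complements is a standard technique in disjunction theory; see for example [KW19]. Our induction over simplices is modelled on the handle induction of [GW99]. The effect of crossing changes and finger moves on fundamental groups is due to Milnor [Mil54] and Casson [Cas86].

## 2. A link map and its formal complement

From now on $\dim N=c+2$ with $c\in\{1,2\}$, and all complexes are finite of dimension at most $c$. Triangulations of $N$ are smooth. An *equivalence* is a weak homotopy equivalence. A map is *$m$-connected* if all its homotopy fibres are $(m-1)$-connected. All diagrams are contravariant, and $\operatorname{holim}$ is the Bousfield–Kan homotopy limit.

### 2.1. Forgetting a component

An *$n$-cube* is a diagram of spaces on the poset of subsets of $[n]$. The inclusions $Q_I\subset Q_J$ for $J\subset I$ make $Q_\bullet$ a cube, and the projection $Q_\bullet\to P_\bullet$ is an objectwise equivalence. Every cell of $Q_\emptyset$ lies in $Q_I$ for a largest $I$, so $Q_\bullet$ is built from free cells. By definition $T(P;N)$ is the space of natural transformations $Q_\bullet\to\mathrm{Conf}_\bullet(N)$. It is therefore a derived mapping space:
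$$T(P;N)\simeq\mathrm{Map}^h(P_\bullet,\mathrm{Conf}_\bullet(N)).\tag{1}$$

Let $K=(K_1,\dots,K_k)$ be a tuple of complexes, with associated cube $Q_\bullet$. Put $B(K)=T(K;N)$, and let $E(K)$ be the space of natural transformations from $Q_\bullet$ to $I\mapsto\mathrm{Conf}_{I\sqcup *}(N)$. Forgetting the point $*$ is an objectwise fibration [FN62]. Hence it induces a Serre fibration
$$p\colon E(K)\to B(K).$$

**Lemma 2.1.** *Let $P=(K,P_n)$. Let $T'$ be the space of pairs $(b,u)$ with $b\in B(K)$ and $u\colon P_n\to p^{-1}(b)$. Then $\mathrm{Link}(P;N)\subset T'\subset T(P;N)$, the second inclusion is an equivalence, and $T'\to B(K)$ is a Serre fibration.*

*Proof.* A point of $T(P;N)$ is a map $u\colon P_n\to E(K)$ together with an extension of $p\circ u$ over $CP_n$. The subspace $T'$ is where this extension is constant. Both spaces are pullbacks of the Serre fibration $\mathrm{Map}(P_n,E(K))\to\mathrm{Map}(P_n,B(K))$, and $B(K)\to\mathrm{Map}(CP_n,B(K))$ is an equivalence. ∎

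### 2.2. The formal complement

We also write $K$ for the disjoint union of the $K_j$, and say that the simplices of $K_j$ have *colour* $j$.

**Definition 2.2.** The **formal complement** of a link map $g\colon K\to N$ is
$$F(g)=p^{-1}(g)=\Big\{s\colon\prod_jCK_j\to N\ \Big|\ s(x)\neq g(x_j)\text{ whenever }x_j\in K_j\Big\}.$$
It contains the complement $W(g)=N\setminus g(K)$ as the subspace of constant maps.

When $g$ is fixed and $L\to K$ is a colour-preserving map, we write $F(L)$ and $W(L)$ for the spaces associated with the composite $L\to N$. We abbreviate $F=F(K)$ and $W=W(K)$.

Let $\mathcal S_j$ be the poset of closed simplices of $K_j$, including the empty simplex, and put $\mathcal S=\prod_j\mathcal S_j$. We regard $\sigma=(\sigma_j)\in\mathcal S$ as a subcomplex of $K$.

**Lemma 2.3.**

1. *In each variable $K_j$, the functor $F$ preserves equivalences and takes homotopy pushouts to homotopy pullbacks.*
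2. *The map $F\to\operatorname{holim}_{\sigma\in\mathcal S}F(\sigma)$ is an equivalence.*
3. *Suppose that $g$ is simplicial for a triangulation of $N$ and injective on each simplex. Then $W(\sigma)\to F(\sigma)$ is an equivalence for all $\sigma\in\mathcal S$.*

*Proof.* Both $E(K)$ and $B(K)$ are derived mapping spaces out of the cube $K_\bullet$. In the variable $K_j$, each space $K_I$ is either constant or the product of $K_j$ with a fixed space. So $K_\bullet$ preserves equivalences and homotopy colimits over contractible posets in each variable. This proves (1). It also proves (2), because $\mathcal S_j$ is contractible and $K_j$ is the homotopy colimit of its simplices.

For (3), choose a vertex in each non-empty $\sigma_j$, and let $v$ be the set of these vertices. The map $F(\sigma)\to F(v)$ is an equivalence by (1). The map $W(\sigma)\to W(v)$ is an equivalence because each simplex collapses to its chosen vertex. A point of $F(v)$ is a map from a product of intervals to $N$. Contracting this product linearly to the corner opposite the cone points deforms $F(v)$ onto $W(v)$. ∎

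We use (2) to identify $F$ with $\operatorname{holim}_\sigma F(\sigma)$, as spaces under $W$.

## 3.  Preliminaries and outline of the proof

### 3.1. Cubes of complements

A cube $X$ on a set $I$ is *$m$-cartesian* if $X(I)\to\operatorname{holim}_{J\subsetneq I}X(J)$ is $m$-connected. We recall the higher Blakers–Massey theorem [Goo92, Theorem 2.3]. Suppose that $I\neq\emptyset$, that every $2$-dimensional face of $X$ is a homotopy pushout, and that $X(I)\to X(I\setminus i)$ is $m_i$-connected for each $i$. Then $X$ is $\big(1+\sum_i(m_i-1)\big)$-cartesian.

**Lemma 3.1.** *Let $V\subset N$ be open. Let $L_1,\dots,L_r$, with $r\geq1$, be closed simplices of dimensions $q_i\le c$ whose intersections with $V$ are pairwise disjoint. Then the cube $J\mapsto V\setminus\bigcup_{i\in J}L_i$ is $\big(1+\sum_i(c-q_i)\big)$-cartesian.*

*Proof.* By disjointness, each $2$-dimensional face is the square of a cover by two open sets, and hence a homotopy pushout. By general position, the inclusion of the complement of $L_i$ into an open subset of $N$ is $(c+1-q_i)$-connected. ∎

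We also need the following case of cofinality.

**Lemma 3.2.** *Let $r\colon\mathcal B\to\mathcal A$ be right adjoint to an inclusion of posets. For every diagram $X$ on $\mathcal A$, the map $\operatorname{holim}_{\mathcal A}X\to\operatorname{holim}_{\mathcal B}X\circ r$ is an equivalence.*

*Proof.* For $\alpha\in\mathcal A$, the poset $\{\beta\mid\alpha\le r(\beta)\}$ has least element $\alpha$, so it is contractible. ∎

### 3.2. Outline of the proof

Let $K\subset N$ be a coloured subcomplex of a triangulation. For a subcomplex $R\subset K$, define
$$F^R=\operatorname*{holim}_{\sigma\in\mathcal S}W(R\cup\sigma).$$
One may think of this as the formal complement of what is left of $K$ after $R$ has been drilled out of $N$. There are maps $W\to F^R\to F^\emptyset\to F$. Here $W\simeq F^K$ because $\mathcal S$ is contractible, and $F^\emptyset\simeq F$ by Lemma 2.3.

**Proposition A.** *The map $W\to F$ is $1$-connected. If $R$ is the $(c-1)$-skeleton of $K$, then $F^R\to F$ is $2$-connected.*

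For the rest of this subsection, $R$ is the $(c-1)$-skeleton. Then $K\setminus R$ is a disjoint union of open discs, properly embedded in $N\setminus R$ and indexed by the set $\Lambda$ of $c$-simplices. For a non-empty family $\mathcal D$ of subsets of $\Lambda$ that is closed under passing to subsets, put
$$H(\mathcal D)=\operatorname*{holim}_{S\in\mathcal D}W(R\cup S).$$
If $\mathcal D$ consists of all subsets, then $H(\mathcal D)\simeq W$. Let $\mathcal T$ be the family of sets that contain at most one simplex of each colour. The map $\mathcal S\to\mathcal T$ that discards simplices of dimension less than $c$ is right adjoint to the inclusion. So Lemma 3.2 gives an equivalence
$$H(\mathcal T)\xrightarrow{\ \simeq\ }F^R.\tag{2}$$

For distinct $a,b\in\Lambda$ of the same colour, let $\mathcal D_{ab}$ be the family of sets that do not contain both $a$ and $b$. Then $\mathcal T$ is the intersection of all the $\mathcal D_{ab}$.

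An **arc** for $K$ is an embedded arc $\gamma$ from the interior of such a simplex $a$ to the interior of $b$, which is normal to $K$ at its ends and otherwise disjoint from $K$. A **ball** for $\gamma$ is an open regular neighbourhood $D$ of $\gamma$. It meets $K$ in two standard unlinked discs $a\cap D$ and $b\cap D$. Put
$$Z(D)=\operatorname*{holim}_{S\in\mathcal D_{ab}}(D\setminus S)\ \simeq\ (D\setminus a)\times^h_D(D\setminus b)\ \simeq\ S^1\times S^1.$$
We have $D\cap W\simeq S^1\vee S^1$, and there is a map of pairs
$$(Z(D),D\cap W)\to(H(\mathcal D_{ab}),W)\to(H(\mathcal T),W)\to(F,W).$$

An **arc class** is an element of $\pi_2(F,W)$ that comes from $\pi_2(Z(D),D\cap W)$ for some arc, using any path in $W$ to the base point. Arc classes are unaffected by small isotopies of $\gamma$ and by shrinking $D$.

**Proposition B.** *The group $\pi_2(F,W)$ is generated by arc classes.*

We prove the two propositions in Sections 4 and 5. In Section 6 we realise each arc class by a link homotopy supported in $D$. The main theorem then follows by induction on $n$.

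## 4. Proposition A: cutting the components open

### 4.1. Connectivity of homotopy limits

For $\sigma\in\mathcal S$, let $\operatorname{supp}\sigma=\{j\mid\sigma_j\ne\emptyset\}$, and put
$$h(\sigma)=\sum_{j\in\operatorname{supp}\sigma}(c-\dim\sigma_j).$$
For $J\subset\operatorname{supp}\sigma$, let $\sigma_J$ be the tuple obtained by replacing the entries outside $J$ with $\emptyset$.

**Lemma 4.1.** *Let $G\to G'$ be a map of diagrams on $\mathcal S$. Suppose that, for each $\sigma$, the cube formed by the maps $G(\sigma_J)\to G'(\sigma_J)$, $J\subset\operatorname{supp}\sigma$, is $(m+h(\sigma))$-cartesian. Then $\operatorname{holim}G\to\operatorname{holim}G'$ is $m$-connected.*

*Proof.* We take the limit one colour at a time. It then suffices to prove the following statement. Let $\mathcal X$ be a diagram of cubes on $\mathcal S_j$. If $\mathcal X(\emptyset)$ is $m$-cartesian, and the cube $\mathcal X(\tau)\to\mathcal X(\emptyset)$ is $(m+c-\dim\tau)$-cartesian for every $\tau\neq\emptyset$, then $\operatorname{holim}\mathcal X$ is $m$-cartesian.

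Let $X(\tau)\to Y(\tau)$ be the map from the initial vertex of $\mathcal X(\tau)$ to the homotopy limit of the other vertices. Factor it through
$$Y'(\tau)=Y(\tau)\times^h_{Y(\emptyset)}X(\emptyset).$$
The map $\operatorname{holim}Y'\to\operatorname{holim}Y$ is a base change of $X(\emptyset)\to Y(\emptyset)$, so it is $m$-connected.

The map $X(\tau)\to Y'(\tau)$ is an equivalence for $\tau=\emptyset$, and is $(m+c-\dim\tau)$-connected otherwise. A lifting problem for $(D^i,\partial D^i)$ against $\operatorname{holim}X\to\operatorname{holim}Y'$ can be solved by induction over the chains $\tau_0<\dots<\tau_l$ in $\mathcal S_j$. Each chain poses a lifting problem for $D^i\times\Delta^l$, relative to its boundary, against $X(\tau_0)\to Y'(\tau_0)$. If $\tau_0\ne\emptyset$, then $l\le c-\dim\tau_0$. So all these problems can be solved when $i\le m$. ∎

### 4.2. Proof of Proposition A

Both assertions follow from the next lemma, by adding the simplices of $K$ in order of increasing dimension.

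**Lemma 4.2.** *Let $R\subset K$ be a subcomplex, and let $\rho\not\subset R$ be a $q$-simplex with $\partial\rho\subset R$. Then $F^{R\cup\rho}\to F^R$ is $(c+1-q)$-connected.*

*Proof.* We may assume that $\rho$ has colour $1$. Write $\sigma=(\sigma_1,\sigma')$ and $U(L)=W(R\cup L)$. Define
$$G(\sigma)=U(\rho\cup\sigma),\qquad G'(\sigma)=U(\sigma)\times^h_{U((\rho\cap\sigma_1)\cup\sigma')}U(\rho\cup\sigma').$$
The map $F^{R\cup\rho}\to F^R$ factors as
$$\operatorname{holim}G\to\operatorname{holim}G'\to\operatorname*{holim}_\sigma U(\sigma).$$

The map $\sigma_1\mapsto\rho\cap\sigma_1$ is right adjoint to the inclusion of the poset of faces of $\rho$, and this poset has greatest element $\rho$. By Lemma 3.2, the map
$$U(\rho\cup\sigma')\to\operatorname*{holim}_{\sigma_1}U((\rho\cap\sigma_1)\cup\sigma')$$
is an equivalence. Hence so is the second map in the factorisation.

For the first map we check the hypothesis of Lemma 4.1 with $m=c+1-q$. If $\sigma_1=\emptyset$, then $G(\sigma)\to G'(\sigma)$ is an equivalence. So there is nothing to prove in that case. When $\sigma_1\neq\emptyset$, the same observation shows that we need only consider the face of the cube on which $1\in J$.

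This face is as cartesian as the cube of complements of the simplices $\rho$ and $\sigma_j$, for $j\in\operatorname{supp}\sigma$, in the open set $V=U(\rho\cap\sigma_1)$. These simplices are pairwise disjoint in $V$. By Lemma 3.1 the cube is $\big(1+(c-q)+h(\sigma)\big)$-cartesian, as required. ∎

### 4.3. Double points

A generic map from a $2$-complex to a $4$-manifold has double points. The following lemma lets us replace it by its image.

**Lemma 4.3.** *Let $c=2$. Let $g\colon K\to N$ be a simplicial link map that is injective except for finitely many double points, and let $\bar K=g(K)$. Then $F(\bar K)\to F(K)$ is $2$-connected.*

*Proof.* We identify one pair of vertices at a time. Suppose that the pair has colour $1$ and image $z$. Up to homotopy, identifying it amounts to attaching an interval that maps constantly to $z$.

For a complex $L$ mapping constantly to $z$, put $F_L=F(L,K_2,\dots,K_k)$. By Lemma 2.3(1), the map induced by the identification is a base change of $F_{D^1}\to F_{S^0}$. This is the diagonal
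$$F_{\mathrm{pt}}\to F_{\mathrm{pt}}\times^h_{F_\emptyset}F_{\mathrm{pt}}.$$
By Lemma 2.3, $F_{\mathrm{pt}}\to F_\emptyset$ is the homotopy limit of the inclusions $W(\sigma')\setminus z\to W(\sigma')$, where $\sigma'$ runs over the tuples of simplices of the other colours. It is $3$-connected by Lemmas 3.1 and 4.1. Its diagonal is therefore $2$-connected. ∎

## 5. Proposition B: arcs

Let $R$ again be the $(c-1)$-skeleton of $K$, and fix a base point in $W$. Let $\Phi(\mathcal D)$ be the homotopy fibre of $W\to H(\mathcal D)$, so that $\pi_1\Phi(\mathcal D)=\pi_2(H(\mathcal D),W)$.

### 5.1. Reduction to two discs

**Lemma 5.1.** *Every $\Phi(\mathcal D)$ is connected. The group $\pi_1\Phi(\mathcal T)$ is generated by the images of the groups $\pi_1\Phi(\mathcal D_{ab})$.*

*Proof.* Let $S$ be a minimal subset of $\Lambda$ not in $\mathcal D$. Then $H(\mathcal D\cup\{S\})\to H(\mathcal D)$ is a base change of
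$$W(R\cup S)\to\operatorname*{holim}_{S'\subsetneq S}W(R\cup S'),$$
which is $1$-connected by Lemma 3.1. Adding the missing subsets one by one shows that $W\to H(\mathcal D)$ is $1$-connected.

For two families $\mathcal D$ and $\mathcal E$, the nerve of $\mathcal D\cup\mathcal E$ is the union of their nerves. Hence
$$\Phi(\mathcal D\cup\mathcal E)\simeq\Phi(\mathcal D)\times^h_{\Phi(\mathcal D\cap\mathcal E)}\Phi(\mathcal E).$$
The components of the right-hand side are the double cosets in $\pi_1\Phi(\mathcal D\cap\mathcal E)$ of the images of $\pi_1\Phi(\mathcal D)$ and $\pi_1\Phi(\mathcal E)$. The left-hand side is connected, so these two images generate. Since $\mathcal T=\bigcap\mathcal D_{ab}$, the second claim follows by induction on the number of pairs. ∎

### 5.2. Proof of Proposition B

By Proposition A and (2), the map $\pi_1\Phi(\mathcal T)\to\pi_2(F,W)$ is surjective. By Lemma 5.1, it remains to show that each $\pi_1\Phi(\mathcal D_{ab})$ is generated by elements coming from balls of arcs.

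Put $W_a=W\cup\operatorname{int}a$, $W_b=W\cup\operatorname{int}b$ and $W_{ab}=W_a\cup W_b$. These are open subsets of $N$, and $W_a\cap W_b=W$. The family $\mathcal D_{ab}$ is the union of the power sets of $\Lambda\setminus a$ and $\Lambda\setminus b$. Therefore $H(\mathcal D_{ab})\simeq W_a\times^h_{W_{ab}}W_b$, and $\pi_1\Phi(\mathcal D_{ab})$ is the triad homotopy group $\pi_3(W_{ab};W_a,W_b)$.

The space $W$ is connected, and the pairs $(W_a,W)$ and $(W_b,W)$ are $1$-connected. For such a triad, Brown and Loday [BL87, §3] prove that the generalised Whitehead product, which is natural in the triad, gives an isomorphism
$$\pi_2(W_a,W)\otimes\pi_2(W_b,W)\xrightarrow{\ \cong\ }\pi_3(W_{ab};W_a,W_b).$$
The source is the non-abelian tensor product. It is generated by symbols $\mu\otimes\nu$, subject to the relations
$$\mu\mu'\otimes\nu=({}^{\mu}\mu'\otimes{}^{\mu}\nu)(\mu\otimes\nu),\qquad \mu\otimes\nu\nu'=(\mu\otimes\nu)({}^{\nu}\mu\otimes{}^{\nu}\nu'),$$
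where the actions are through $\pi_1W$.

By transversality, $\pi_2(W_a,W)$ is generated by small normal discs to $a$, each joined to the base point by a path in $W$. This generating set is closed under inversion and under the action of $\pi_1W$. The same holds for $b$. By the relations above, the triad group is generated by the elements $\mu\otimes\nu$ in which both $\mu$ and $\nu$ are of this form.

Since $\dim N\geq3$, we may deform the two paths so that they join up to an arc $\gamma$ from $a$ to $b$ through the base point. Then $\mu$ and $\nu$ are represented in a ball $D$ for $\gamma$. By naturality, $\mu\otimes\nu$ comes from
$$\pi_3(D;D\cap W_a,D\cap W_b)=\pi_2(Z(D),D\cap W).$$
This proves Proposition B. ∎

## 6. Proof of the main theorems

### 6.1. Moving the link inside a ball

Let $g_0$ be the inclusion of $K\subset N$. Let $g_t$, for $t\in[0,1]$, be a homotopy supported in finitely many disjoint balls of arcs. We require that in each ball $D$ it moves $a\cap D$ by a compactly supported isotopy of $D$, and keeps $b\cap D$ fixed. Since $a$ and $b$ have the same colour, $g_t$ is a link homotopy. Put
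$$\mathcal F=\{(t,s)\mid s\in F(g_t)\},\qquad \mathcal W_D=\{(t,y)\mid y\in D\setminus g_t(K)\}\subset\mathcal F.$$
The projection $\mathcal F\to[0,1]$ is a Serre fibration. It follows that the inclusion
$$\{(t,u)\mid u\colon P_n\to F(g_t)\}\hookrightarrow\mathrm{Map}(P_n,\mathcal F)\tag{3}$$
is an equivalence. So we may construct homotopies in $\mathcal F$ without keeping track of the coordinate $t$.

**Lemma 6.1.** *Let $\delta$ be a disc in $Z(D)$ whose boundary is a loop $\ell$ in $D\cap W$. Then every disc in $\mathcal W_D$ with boundary $\ell$ is homotopic in $\mathcal F$, relative to $\ell$, to the image of $\delta$.*

*Proof.* Repeat the constructions of Section 3.2, replacing $W(L)$ and $F(L)$ by the total spaces of the families $W(g_t|_L)$ and $F(g_t|_L)$ over $[0,1]$. Each $F(L)$ is equivalent to its total space, so Lemma 2.3(2) still applies. We obtain a commutative diagram
$$\begin{array}{ccccc}
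D\cap W&\longrightarrow&Z(D)&\longrightarrow&F\\
\downarrow&&\downarrow&&\downarrow\\
\mathcal W_D&\longrightarrow&\mathcal Z(D)&\longrightarrow&\mathcal F,
\end{array}$$
where
$$\mathcal Z(D)=\operatorname*{holim}_{S\in\mathcal D_{ab}}\{(t,y)\mid y\in D\setminus g_t(S)\}.$$
No $S\in\mathcal D_{ab}$ contains both $a$ and $b$, and each of these simplices on its own moves by an ambient isotopy. Hence $\mathcal Z(D)\simeq Z(D)\simeq S^1\times S^1$. The two discs form a sphere in $\mathcal Z(D)$, and this sphere is null-homotopic. ∎

### 6.2. Dimension 3

*Proof of Theorem 1.5(1).* We show by induction on $n$ that the inclusion is $1$-connected. The case $n=0$ is trivial. Write $P=(K,P_n)$ and work with the space $T'$ of Lemma 2.1.

*Components.* By induction and the fibration $T'\to B(K)$, every point of $T'$ can be joined to a pair $(g,u)$ in which $g$ is a link map. By general position, we may take $g$ to be the inclusion of a subcomplex. By Proposition A, the map $u\colon P_n\to F$ deforms into $W$. This gives a link map.

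*Paths.* Let $\omega$ be a path in $T'$ between link maps, which we may assume to be PL embeddings. We must deform $\omega$, relative to its ends, to a link homotopy.

By induction, the projection of $\omega$ to $B(K)$ is homotopic to a link homotopy of $K$. By general position, we may take this link homotopy to be a sequence of ambient isotopies and crossing changes. It then extends to a link homotopy $\lambda$ of $P$ that starts where $\omega$ starts: carry the last component along with the isotopies, and push it out of the way of each crossing change. The path $\lambda^{-1}\omega$ projects to a null-homotopic loop, so it can be deformed into a fibre of $T'\to B(K)$.

We may therefore assume that $K\subset N$ stays fixed, and that $\omega$ is a map
$$(P_n\times[0,1],\ P_n\times\{0,1\})\to(F,W).$$
By Proposition A, we can arrange that the vertices of $P_n$ move in $W$. Each edge then determines an element of $\pi_2(F,W)$. By Proposition B, we can deform $\omega$ so that it takes values in $W$ outside finitely many small squares, and represents an arc class on each square. We place these squares in disjoint time intervals. We also arrange that the rest of $P_n$ is stationary while a square is traversed.

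The parts of $\omega$ that lie in $W$ are already link homotopies. It remains to treat a path of the following kind. It is stationary, with values in $W$, outside an interval $e$ in an edge of $P_n$. On $e\times[0,1]$ it is given by a map $\delta$ to $Z(D)$. This map is constant at a point of $D\cap W$ on three sides of the square, and is a loop $\ell$ in $D\cap W$ on the side $e\times\{1\}$.

By general position, $\ell$ and the stationary part miss the arc $\gamma$. They then miss a thin closed regular neighbourhood $D_0\subset D$ of $\gamma$. Let $g_t$ be the crossing change that pushes $a$ along $\gamma$ and through $b$ inside $D_0$.

The space $V=D\setminus(K\cup D_0)$ lies in every $D\setminus g_t(K)$, and is homotopy equivalent to a sphere with four punctures. Thus
$$\pi_1V=\langle x_1,x_2,x_3,x_4\mid x_1x_2x_3x_4\rangle,$$
where $x_1,x_3$ are meridians of $a$, and $x_2,x_4$ are meridians of $b$. For $i=0,1$, let $G_i$ be the kernel of $\pi_1V\to\pi_1(D\setminus g_i(K))$. By the Wirtinger presentation, one of these kernels is normally generated by $x_1x_3$ and the other by $x_2x_4$. Hence $\pi_1V/G_0G_1\cong\mathbb Z^2$, and the quotient map is given by the linking numbers with $a$ and $b$.

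These linking numbers vanish on $\ell$, because $\ell$ is null-homotopic in $Z(D)$. So $[\ell]=[\ell_0][\ell_1]$ for loops $\ell_i$ in $V$ with $[\ell_i]\in G_i$. Now perform the following link homotopy.

1. Run $g_t$ from $t=0$ to $t=1$.
2. Deform the constant loop on $e$ to $\ell_1$, inside $D\setminus g_1(K)$.
3. Run $g_t$ back to $t=0$.
4. Deform $\ell_1$ to $\ell$, inside $D\setminus g_0(K)$.

Regard this as a map $P_n\times[0,1]\to\mathcal F$. Outside $e$ only the coordinate $t$ moves. Contracting the loop that $t$ traces makes the map stationary there. On $e\times[0,1]$ the map is then a disc in $\mathcal W_D$ with the same boundary as $\delta$. By Lemma 6.1 and (3), our link homotopy is homotopic in $T'$, relative to its ends, to the given path. ∎

### 6.3. Dimension 4

*Proof of Theorem 1.5(2).* We again use induction on $n$. Every point of $T'$ can be joined to a pair $(g,u)$ in which $g$ is a link map. By general position and subdivision, we may assume that $g$ is as in Lemma 4.3. That lemma shows that $u\colon P_n\to F(K)$ lifts, up to homotopy, to $F(\bar K)$. Precomposition with $K\to\bar K$ preserves link maps, so it suffices to treat the tuple $(\bar K,P_n)$. We may thus assume that $K$ is a subcomplex of $N$.

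By Proposition A, we can deform $u$ so that it maps the $1$-skeleton of $P_n$ into $W$. By Proposition B, each $2$-simplex then represents a product of arc classes. Choose the finitely many arcs $\gamma_i$ that occur to be pairwise disjoint, with pairwise disjoint balls $D_i$. After a further homotopy, there are disjoint discs $\Delta_i\subset P_n$ such that:

- $u$ maps the closure $P'$ of $P_n\setminus\bigcup_i\Delta_i$ into $W$;
- $u|_{\Delta_i}$ comes from a disc in $Z(D_i)$, whose boundary is a loop $\ell_i$ in $D_i\cap W$.

Since $2+1<4$, we may also assume that $u(P')$ misses every $\gamma_i$.

Let $g_t$ perform a finger move along each $\gamma_i$, pushing one sheet through the other. Choose the fingers thin enough to miss $u(P')$. A finger move changes the fundamental group of the complement by imposing the relation that the two meridians commute [Cas86, Lecture I]. Hence $\pi_1(D_i\setminus g_1(K))\cong\mathbb Z^2$. The loop $\ell_i$ has zero linking number with both sheets, so it bounds a disc in $D_i\setminus g_1(K)$.

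These discs extend $u|_{P'}$ to a map $u_1\colon P_n\to W(g_1)$. The pair $(g_1,u_1)$ is a link map. The maps $u$ and $u_1$ are homotopic in $\mathcal F$: on $P'$ use the homotopy $(x,t)\mapsto(t,u(x))$, and extend it over each $\Delta_i$ by Lemma 6.1. By (3), the points $(g_0,u)$ and $(g_1,u_1)$ lie in the same component of $T'$. ∎

*Proof of Corollary 1.6.* By (1), a homotopy coherent lift is a formal link map whose underlying maps $P_i\to N$ are homotopic to the $A_i$. These homotopy classes are constant on components of $T(P;N)$. Now apply Theorem 1.5(2). ∎

### 6.4. Koschorke's conjecture

It remains to show that, for link maps, no information is lost by forgetting the coherences.

*Proof of Theorem 1.1.* For $0\le m\le n$, let $T_m$ be the derived mapping space from $P_\bullet$ to $\mathrm{Conf}_\bullet(N)$, both restricted to the subsets that contain $M=\{m+1,\dots,n\}$. We get restriction maps
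$$T(P;N)\simeq T_n\to T_{n-1}\to\dots\to T_0=\mathrm{Map}(P_{[n]},\mathrm{Conf}_{[n]}(N)).$$
By Theorem 1.5(1), it suffices to prove the following for each $m\geq1$: if two PL link maps $f$ and $f'$ lie in the same component of $T_{m-1}$, then they lie in the same component of $T_m$.

Consider the following derived mapping spaces of cubes indexed by $J\subset[m-1]$:
$$E_m=\mathrm{Map}^h\big(P_{J\cup M},\ \mathrm{Conf}_{J\cup\{m\}\cup M}(N)\big),\qquad B_m=\mathrm{Map}^h\big(P_{J\cup M},\ \mathrm{Conf}_{J\cup M}(N)\big).$$
Forgetting the point $m$ gives a map $p\colon E_m\to B_m$. As in Lemma 2.1,
$$T_{m-1}\simeq\mathrm{Map}(P_m,E_m),\qquad T_m\simeq\mathrm{Map}(P_m,E_m)\times^h_{\mathrm{Map}(P_m,B_m)}B_m.$$

Evaluation at a vertex $v\in P_m$ makes $T_m\to T_{m-1}$ a map over $E_m$. Let $e\in E_m$ be the image of $f$. It consists of the components $f_j$ for $j\neq m$, together with the point $f_m(v)$. Let $F_m$ be the homotopy fibre of $p$ through $e$. The map on homotopy fibres over $e$ is
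$$\mathrm{Map}_*(P_m,F_m)\to\mathrm{Map}_*(P_m,E_m).$$
Since $P_m$ is a connected graph, on components this is the map
$$\mathrm{Hom}(\pi_1P_m,\pi_1F_m)\to\mathrm{Hom}(\pi_1P_m,\pi_1E_m),\tag{4}$$
which is equivariant for $\pi_1(E_m,e)$. The orbits on the two sides are the components of $T_m$ and $T_{m-1}$ that lie over the component of $e$. An equivariant injection is injective on orbits. So it suffices to show that $\pi_1(F_m,e)\to\pi_1(E_m,e)$ is injective.

Since $N$ is non-compact, pushing in along a properly embedded ray gives an embedding $\phi\colon N\to N$ that is isotopic to the identity through embeddings and misses a point $z$. The formula $x\mapsto(\phi\circ x,z)$ defines maps
$$\mathrm{Conf}_{J\cup M}(N)\to\mathrm{Conf}_{J\cup\{m\}\cup M}(N)$$
that are natural in $J$. They induce a map $s\colon B_m\to E_m$ with $p\circ s\simeq\mathrm{id}$.

The point $e$ lies in the same component as $s(p(e))$. Indeed, first apply the isotopy to $e$. Then move $\phi(f_m(v))$ to $z$ in the complement of the other components, which is connected. It follows that $\pi_2(E_m,e)\to\pi_2(B_m,p(e))$ is surjective. The long exact sequence of $p$ now gives the required injectivity. ∎

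## 7. Applications and examples

### 7.1. Milnor's link group

*Proof of Theorem 1.7.* By Proposition A, the map $\pi_1W\to\pi_1F$ is surjective, and its kernel is the image of $\pi_2(F,W)$. For a ball $D$ of an arc, the kernel of $\pi_1(D\cap W)\to\pi_1Z(D)$ is normally generated by the commutator of the two meridians. By Proposition B, the kernel of $\pi_1W\to\pi_1F$ is therefore normally generated by commutators of meridians of the same colour.

Conversely, take any two meridians of the same colour. The space $F$ does not depend on the triangulation, so after subdividing we may assume that they encircle distinct simplices. Their paths to the base point form an arc, and their commutator is the boundary of an arc class. ∎

### 7.2. Deciding link homotopy

**Corollary 7.1.** *Let $P_1,\dots,P_n$ be connected graphs. There is an algorithm that decides whether two polygonal link maps $P\to\mathbb R^3$ with rational vertices are link homotopic.*

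*Proof.* The two Gauss maps are piecewise linear, with rational coefficients, and take values in a large cube in $\mathbb R^{3n}$ centred at the origin. Triangulate so that both maps are simplicial and the diagonals $x_i=x_j$ form a subcomplex. After a barycentric subdivision, the simplices disjoint from the diagonals form a finite model of $\mathrm{Conf}_{[n]}(\mathbb R^3)$ that contains both images. This space is simply connected.

Filakovský and Vokřínek [FV20] give an algorithm that decides whether two simplicial maps from a finite complex to a finite simply connected complex are homotopic. Now apply Theorem 1.1. ∎

For circles this recovers the decidability result of [HL90].

### 7.3. The hypotheses

**Example 7.2 (Closed manifolds).** Theorem 1.1 fails for $N=S^3$. We have $\mathrm{Conf}_{[2]}(S^3)\simeq S^3$, so the Gauss map of every two-component link is null-homotopic. However, for any $3$-manifold $N$, general position gives a bijection
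$$\pi_0\mathrm{Link}(P;N\setminus\mathrm{pt})\to\pi_0\mathrm{Link}(P;N).$$
So the Gauss map in $N\setminus\mathrm{pt}$ is a complete invariant of links in $N$.

**Example 7.3 (Two spheres in $4$-space).** The surjection in Theorem 1.5(2) is not injective in general. For two $2$-spheres in $\mathbb R^4$ we have
$$\pi_0T(P;\mathbb R^4)=[S^2\times S^2,S^3]\cong\mathbb Z/2.$$
Kirk [Kir88] showed that there are infinitely many link homotopy classes in this case. Surjectivity recovers the theorem of Fenn and Rolfsen [FR86] that the non-zero element is realised by a link map.
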